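\documentclass[a4paper]{amsart}

\title{Topological modular forms from gauging and string orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand\TT{\mathbb T}
\newcommand\ZZ{\mathbb Z}
\newcommand\CP{\mathbb{CP}}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\sE{\mathsf E}
\newcommand\sM{\mathsf M}
\newcommand\sU{\mathsf U}
\newcommand\Tori{\mathrm{Tori}}
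\newcommand\Sp{\mathrm{Sp}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\CAlg{\mathrm{CAlg}}
\newcommand\QCoh{\mathrm{QCoh}}
\newcommand\PrL{\mathrm{Pr}^{\mathrm L}}
\newcommand\TMF{\mathrm{TMF}}
\newcommand\gTMF{\mathbf{TMF}}
\newcommand\MU{\mathrm{MU}}
\newcommand\MUP{\mathrm{MUP}}
\newcommand\op{\mathrm{op}}
\newcommand\EFT{\textrm{-}\mathrm{EFT}}
\newcommand\Map{\operatorname{Map}}
\newcommand\Fun{\operatorname{Fun}}
\newcommand\Spec{\operatorname{Spec}}

\begin{document}

\begin{abstract}
  We characterize equivariant topological modular forms by two
  properties expected of $2\vert1$-dimensional supersymmetric field
  theories: anomaly-free fermionic twists are trivial, and circle
  symmetries can be gauged.  Namely, $\TMF$ is the initial global ring
  spectrum on tori with these properties, and every other one is
  obtained from it by extension of scalars.  This provides a
  comparison map for the Stolz--Teichner conjecture in any model of
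  field theories that gives such a ring spectrum.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

In this paper, we ask why supersymmetric Euclidean field theories
(EFTs) of dimension $2\vert1$ should be related to the cohomology
theory $\TMF$ of topological modular forms, as Stolz and Teichner
conjectured \cite{ST04,ST11} following Segal \cite{Segal}.  In
dimension $1\vert1$, the link with $K$-theory is explicit.  Stoffel
\cite{Stoffel} assigns a twisted EFT to each twisted vector bundle on
an orbifold $\mathfrak X$ and recovers the Chern character by
dimensional reduction.  One dimension higher there are no geometric
cocycles to start from, and we know of no construction of the
corresponding map
\begin{equation}
  \label{eq:comparison}
  \TMF^n(\mathfrak X) \to 2\vert1\EFT^n(\mathfrak X)/\text{concordance}.
\end{equation}
Our main goal is to show that such a map is forced, uniquely, by two
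formal properties of the target.  Neither property mentions elliptic
curves, modular forms or periodicity.  Our first task is to formulate
them for an arbitrary multiplicative equivariant cohomology theory.
Next, we construct from any theory that has them an oriented elliptic
curve.  It will turn out that the theories in question are precisely
the algebras over $\TMF$.

\subsection{Field theories and global rings}
\label{sec:global-rings}

The conjecture states that concordance classes of fully extended
$2\vert1$-EFTs of degree $n$ over a manifold $X$ are in bijection with
$\TMF^n(X)$; see \cite{BE24} for a survey.  Field theories can be
coupled to gauge fields, and should then represent equivariant
cohomology classes \cite[section~1]{ST11}.  We only need gauge groups
that are tori, and we organize the expected structure as follows.

Let $\Tori$ be the $\infty$-category of classifying spaces $BT$ of
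compact tori.  The categories of genuine $T$-spectra form a functor
$\Sp_\bullet$ on $\Tori^\op$ \cite{LNP}.  A \emph{global ring} $R$
consists of $E_\infty$-rings $R_T \in \CAlg(\Sp_T)$ and coherent maps
$\alpha^*R_T \to R_{T'}$, for $\alpha\colon BT' \to BT$, which are
equivalences when $\alpha$ comes from an injective homomorphism.
Formally, $R$ is a section of the cocartesian fibration classified by
$\CAlg(\Sp_\bullet)$.  By \cite{LNP}, every $E_\infty$-ring in
Schwede's global spectra \cite{Schwede} gives an example.  We call the
value $A$ of $R$ at the trivial group its \emph{underlying ring}.  For
a virtual complex representation $V = \sum n_i[x_i]$ of $T$, where the
$x_i$ are characters, we write
\begin{equation*}
  R_n(T,V) = \pi_n^T(R_T \otimes S^V), \qquad
  q(V) = \sum n_ix_i^2 \in H^4(BT;\ZZ).
\end{equation*}

In the intended example, $R_n(T,V)$ is a group of concordance classes
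of $T$-gauged theories, twisted by the anomaly of free fermions with
values in $V$.  That anomaly depends only on $\dim V$ and $q(V)$.
Accordingly, we call $R$ \emph{string orientable} if
\begin{itemize}
\item[(S)] the $R_T$-modules $R_T \otimes S^V$ and $R_T$ are
  equivalent whenever $\dim V = 0$ and $q(V) = 0$.
\end{itemize}
We do not choose these equivalences, and we ask for no compatibility
between them.

\subsection{Gauging and the universal property}
\label{sec:gauging}

Let $\TT$ be the circle group and $t \in \pi_1^\TT(\mathbb S)$ the
transfer of $1 \in \pi_0(\mathbb S)$.  Each character $x$ of $T$ gives
a class $t_x = x^*t \in R_1(T,0)$.  It corresponds to the sigma model
whose target is a circle, rotated by $T$ through $x$.

Gauging is, intuitively, integration over the connections for a
nonanomalous circle symmetry.  It lowers $n$ by one, and gauging the
rotations of the circle sigma model leaves the trivial theory.  Write
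$p\colon T \times \TT \to T$ and $z\colon T \times \TT \to \TT$ for
the projections, and $i_x$ for the section $z = x$ of $p$.  We call
$R$ \emph{gaugeable} if there exist homomorphisms
\begin{equation*}
  \textstyle\int\colon R_{n+1}(T \times \TT, p^*V) \to R_n(T,V),
\end{equation*}
for all $T$, $V$ and $n$, such that
\begin{itemize}
\item[(G1)] $\int$ commutes with pullback along homomorphisms $T' \to T$;
\item[(G2)] $\int (f \cdot p^*g) = (\int f) \cdot g$ for $g \in R_*(T,0)$;
\item[(G3)] $\int (t_{z-x} \cdot f) = i_x^*f$ for every character $x$ of $T$.
\end{itemize}
This is a condition on homotopy groups only.

Let $\cG$ be the full subcategory of global rings that are string
orientable and gaugeable.  Let $\gTMF$ be the global ring of
equivariant topological modular forms \cite{Survey,GM,GLP}.  Our main
result is the following.

\begin{theorem}
  \label{thm:main}
  The global ring $\gTMF$ is an initial object of $\cG$.  For every $R
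  \in \cG$, with underlying ring $A$, the induced map
  \begin{equation*}
    \gTMF \otimes_\TMF A \to R
  \end{equation*}
  is an equivalence.  Thus, $R \mapsto A$ is an equivalence from $\cG$
  to the $\infty$-category of $E_\infty$-algebras over $\TMF$.
\end{theorem}

The theorem is unconditional, and the field-theoretic dictionary above
plays no role in its proof.  It does not prove the Stolz--Teichner
conjecture, since we do not construct a global ring of field theories.
For any model that yields an object of $\cG$, however, it produces the
map \eqref{eq:comparison} on quotients of manifolds by compact abelian
Lie groups, and a periodicity element of degree $576$.  It also
reduces the conjecture for compact such quotients to the case of a
point (corollary~\ref{cor:eft}).

The earlier comparisons known to us go from field theories to Tate
$K$-theory and to cohomology with coefficients in modular forms
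\cite{Cheung,BE20,BE23}.  These targets have chromatic height at most
one.  Periodicity has been studied from the physical side in
\cite{JFY,Pei}.  In homotopy theory, the closest result is Gepner and
Meier's computation $\TMF^\TT \simeq \TMF \oplus \Sigma\TMF$
\cite{GM}, to which our theorem is a converse.  Lurie's description of
$\TMF$ by oriented elliptic curves \cite{EllII} is an essential input,
and his discussion of $2$-equivariance \cite[section~5]{Survey}
already suggests that twists by $H^4(BT)$ are special to elliptic
curves.

We borrow several other ideas.  The link between string orientations
and the theorem of the cube is due to Ando, Hopkins and Strickland
\cite{AHS}.  The dictionary between representation spheres and
divisors appears in Greenlees's work \cite{Greenlees}, and group laws
are extracted from the values of a global ring on tori by Hausmann
\cite{Hausmann}.  The reading of wrong-way maps in equivariant $\TMF$
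as gauging is standard in physics; see Lin and Yamashita \cite{LY}.

\subsection{Notation and conventions}
\label{sec:notation}

We follow \cite{HTT,HA} for $\infty$-categories, and write $\PrL$ for
presentable ones and left adjoints.  Spectral schemes and stacks are
nonconnective, and $\pi_n\mathcal F$ denotes a homotopy sheaf.  A
\emph{line bundle} is a module locally equivalent to the structure
sheaf; this is stronger than being invertible.

Characters are written additively, and $[x]$ is the one-dimensional
representation with character $x$.  Thus $[x][y] = [x+y]$, and $[0]$
is the unit of the representation ring.  We often leave the pullback
of a representation implicit.  Since the automorphism group of a
complex representation is connected, reordering its summands
introduces no signs.

An \emph{elliptic curve} over an $E_\infty$-ring $A$ is a strict
abelian group object $\sE$ in flat spectral $A$-schemes whose
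underlying scheme is an elliptic curve over $\pi_0A$.  Preoriented
abelian group objects are the same as finite-product-preserving
functors $BT \mapsto \sE_T$ on $\Tori$, where $\sE_\TT = \sE$
\cite[section~3]{GM}.  Oriented elliptic curves are classified by a
spectral Deligne--Mumford stack $\sM$ with $\Gamma(\sM,\cO) = \TMF$
\cite[section~7]{EllII}, and $\sU \to \sM$ denotes the universal one.
Finally, $\MUP$ is the periodic complex bordism $E_\infty$-ring.

\section{Twists and gauging}
\label{sec:twists}

In this section, we translate the two axioms into statements about
modules.  The main point is that, for a string orientable theory,
gauging determines the $\TT$-fixed points completely.

\subsection{Basic definitions}
\label{sec:basic}

Fix a global ring $R$.  Let $\cC_T = \Mod_{R_T}(\Sp_T)$, with unit
$\cO$ and fixed point functor $\Gamma\colon \cC_T \to \Mod_A$.  These
categories form a functor
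\begin{equation*}
  \cC_\bullet\colon \Tori^\op \to \CAlg(\PrL).
\end{equation*}
Each has a compact unit and is generated by dualizable objects.  Hence
the right adjoint $\alpha_*$ of a pullback functor $\alpha^*$
preserves colimits and satisfies the projection formula.

We write $M(V) = M \otimes S^V$.  Note that $\cO([0]) = \Sigma^2\cO$
and $\cO([-x]) \simeq \cO([x])$.  For an actual representation $V$
with unit sphere $S(V)$, let $\cO_V$ be the dual of $\cO \otimes
S(V)_+$.  The Euler class $a_V\colon S^0 \to S^V$ gives a cofiber
sequence
\begin{equation}
  \label{eq:euler}
  \cO(-V) \xrightarrow{a_V} \cO \to \cO_V.
\end{equation}
If $x_1, \dots, x_m$ is a basis for the characters of $T/H$, then $T/H
= \prod S([x_j])$.  Therefore the objects $\cO(V)$ generate $\cC_T$.

On $T \times \TT$ we have $\cO_{[z-x]} = i_{x*}\cO$, because $i_x$ is
injective.  So each $M \in \cC_{T\times\TT}$ gives a cofiber sequence
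\begin{equation}
  \label{eq:restriction}
  p_*\bigl(M(-[z-x])\bigr) \to p_*M \to i_x^*M.
\end{equation}
For $M = \cO(V + [z-x])$, with $V$ pulled back from $T$, the
connecting map is the transfer.  We get a long exact sequence
\begin{equation}
  \label{eq:les}
  \cdots \to R_{n-1}(T,V) \xrightarrow{t_{z-x}p^*} R_n(T\times\TT,V)
  \xrightarrow{a_{[z-x]}} R_n(T\times\TT,V+[z-x]) \to \cdots.
\end{equation}
In particular, $a_{[z-x]}t_{z-x} = 0$.  By \eqref{eq:restriction}, the
kernel of $i_x^*$ consists of multiples of $a_{[z-x]}$, so
\begin{equation}
  \label{eq:frobenius}
  t_{z-x} \cdot f = t_{z-x} \cdot p^*i_x^*f
  \quad\text{for } f \in R_*(T\times\TT,V).
\end{equation}

\subsection{The cube and the transfer}
\label{sec:cube}

Let $x,y,z$ be the coordinates on $\TT^3$ and put
\begin{equation*}
  \Theta = ([x]-[0])([y]-[0])([z]-[0]).
\end{equation*}

\begin{lemma}
  \label{lem:cube}
  The global ring $R$ is string orientable if and only if $\cO(\Theta)
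  \simeq \cO$.  In that case $\cO(V)$ depends, up to an even
  suspension, only on $q(V)$.
\end{lemma}

\begin{proof}
  The condition is necessary, since $\dim\Theta = 0$ and $q(\Theta) =
  0$.  Suppose it holds, and let $I$ be the augmentation ideal of the
  representation ring of $\TT^r$.  The group $I^3$ is generated by
  pullbacks of $\Theta$.  Thus the homomorphism $V \mapsto \cO(V)$ to
  the Picard group kills $I^3$, as well as all $[x]-[-x]$.

  Let $x_1,\dots,x_r$ be the coordinates and $u_i = [x_i]-[0]$.
  Modulo $I^3$, the representation ring is spanned by $[0]$, the $u_i$
  and the $u_iu_j$, and we have $u_i^2 \equiv [-x_i]u_i^2 =
  [x_i]+[-x_i]-2[0]$.  So, modulo both kinds of relations, it is
  spanned by $[0]$, the $[x_i]$, and the $[x_i+x_j]$ with $i<j$.  The
  homomorphism $(\dim,q)$ kills the relations and takes linearly
  independent values on these elements.  Its kernel is therefore
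  generated by the relations, which proves (S).  The last claim
  follows from $\cO([0]) = \Sigma^2\cO$.
\end{proof}

Recall that $t_0$ is the Hopf class $\eta$.  We put $\tilde t_x = t_x
- \eta$.

\begin{lemma}
  \label{lem:additive}
  If $R$ is string orientable, then $\tilde t_{x+y} = \tilde t_x +
  \tilde t_y$.
\end{lemma}

\begin{proof}
  Let $L$ be the standard representation of $\TT$.  The loop of
  rotations of $L$ is a loop of equivariant automorphisms of $S^L$,
  and defines a class $j \in \pi_1^\TT(\mathbb S)$.  We first check
  that $j = \pm t$.  The class $j$ is the stable difference between
  the action and the projection $S^1_+ \wedge S^L \to S^L$, where
  $\TT$ acts trivially on $S^1$.  The two maps agree on $S^1_+ \wedge
  S^0 \cup \{1\}_+ \wedge S^L$, whose complement is a single free cell
  $\TT \times e^2$.  Their difference on that cell is the map $S^2 \to
  S^L$ swept out by a rotating ray, which has degree $\pm1$.  So $j$
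  is, up to sign, the composition
  \begin{equation*}
    \Sigma S^L \to \Sigma(S^L/S^0) = \Sigma^2\TT_+
    \simeq \TT_+ \wedge S^L \to S^L,
  \end{equation*}
  which is the Pontryagin--Thom definition of $t$.

  Now consider the inclusion $i\colon B\TT^2 \to B\TT^3$ of $z = 0$.
  The third circle acts by automorphisms of this map, and therefore by
  monoidal automorphisms of the functor $i^*$.  For each invertible $M
  \in \cC_{\TT^3}$ we get a loop of automorphisms of $i^*M$, that is,
  an element $d(M) \in R_1(\TT^2,0)$.  It depends only on the
  equivalence class of $M$, and is additive under tensor products.
  For a character $w$ of $\TT^2$, we have $d(\cO([w])) = 0$ and
  $d(\cO([w+z])) = w^*j$.  Hence
  \begin{equation*}
    0 = d(\cO(\Theta)) = \pm(t_{x+y} - t_x - t_y + t_0).
  \end{equation*}
  The general case follows by pullback.
\end{proof}

\subsection{The fixed points of a circle}
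\label{sec:fixed-points}

Consider the following condition on $R$:
\begin{itemize}
\item[(B)] for every $T$, the map $\cO \to p_*\cO([z])$ adjoint to
  $a_{[z]}$ is an equivalence in $\cC_T$.
\end{itemize}
It can be tested on the generators $\cO(V)$.  By \eqref{eq:les}, it is
therefore equivalent to the bijectivity of all maps
\begin{equation}
  \label{eq:splitting}
  R_n(T,V) \oplus R_{n-1}(T,V) \to R_n(T\times\TT,V), \quad
  (g,h) \mapsto p^*g + \tilde t_z\,p^*h.
\end{equation}

\begin{proposition}
  \label{prop:B}
  A string orientable global ring is gaugeable if and only if it
  satisfies \textup{(B)}.
\end{proposition}

\begin{proof}
  Suppose $R$ is gaugeable, and let $f \in R_n(T\times\TT,V)$.  We
  work on $T \times \TT \times \TT$, with last coordinates $y$ and
  $z$, and write $f(y)$, $f(z)$ for the two pullbacks of $f$.  Gauging
  $z$, we find by (G3) and lemma~\ref{lem:additive} that
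  \begin{equation*}
    \textstyle
    f(y) = \int t_{z-y}f(z) = \int t_zf(z) - \int \tilde t_yf(z).
  \end{equation*}
  By (G1)--(G3), this says that $f = p^*i_0^*f \pm \tilde
  t_z\,p^*\!\int f$.  So \eqref{eq:splitting} is surjective.

  If $(g,h)$ lies in its kernel, then $g = 0$ by restriction to $z=0$.
  Thus $t_z\,p^*h = p^*h \cdot \eta$.  Gauging gives $h = \Psi(h)\eta$,
  where $\Psi(h) = \int p^*h$.  The operator $\Psi$ commutes with
  multiplication by $\eta$, so $h = \Psi^4(h)\eta^4 = 0$.

  Conversely, given (B), define $\int(p^*g + \tilde t_z\,p^*h) = h$.
  Then (G1) and (G2) are clear.  Property (G3) follows from
  \eqref{eq:frobenius} and $t_{z-x} = \tilde t_z + p^*(\eta - \tilde
  t_x)$.
\end{proof}

From now on, we only use (S) and (B).  For $k \in \ZZ$, let $\Gamma_k$
be the $A$-module of $\TT$-fixed points of $\cO(k[z])$.  There are
cofiber sequences
\begin{equation}
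  \label{eq:gamma}
  \Gamma_{k-1} \to \Gamma_k \to \Sigma^{2k}A,
\end{equation}
and (B) gives $\Gamma_1 \simeq A$.  In particular, all $\Gamma_k$ are
dualizable.

\section{The K\"unneth formula}
\label{sec:kunneth}

Fix $R \in \cG$.  The goal of this section is to show that the
categories $\cC_T$ behave like categories of sheaves on the powers of
a single space.  We write $\otimes_A$ for the tensor product of
presentable categories over $\Mod_A$.

\begin{theorem}
  \label{thm:kunneth}
  The functor $\cC_\TT \otimes_A \dots \otimes_A \cC_\TT \to
  \cC_{\TT^r}$ induced by the projections is an equivalence.
\end{theorem}

The proof occupies the next two subsections.

\subsection{Full faithfulness}

For $N \in \cC_\TT$, consider the base change map $\cO \otimes_A
\Gamma(N) \to p_*z^*N$ in $\cC_T$.  It is an equivalence for $N =
\cO([z])$ by (B), and for $N = \cO_{[z]}$ because both sides are then
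$\cO$.  By \eqref{eq:euler}, it is an equivalence for all
$\cO(k[z])$.  These generate $\cC_\TT$ by lemma~\ref{lem:cube}, so it
is always an equivalence.  The projection formula now gives
\begin{equation}
  \label{eq:external}
  \Gamma(p^*M \otimes z^*N) \simeq \Gamma(M) \otimes_A \Gamma(N).
\end{equation}
By induction on $r$, the functor in the theorem is fully faithful on
the compact generators $\cO(k_1[x_1]) \boxtimes \dots \boxtimes
\cO(k_r[x_r])$.  It preserves colimits and compact objects, so it is
fully faithful.

\subsection{Generating the diagonal}

The image $\cD \subset \cC_{\TT^r}$ is a localizing subcategory closed
under tensor products.  The forms $x_i^2$ and $(x_i-x_j)^2$ span
$H^4(B\TT^r;\ZZ)$.  So, by lemma~\ref{lem:cube}, it suffices to show
that $\cD$ contains the objects $\cO(\pm[x_i-x_j])$.  We may assume
$r=2$, with coordinates $x,y$.  By \eqref{eq:euler}, it is enough to
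show that $\cO_{[x-y]} \in \cD$.

Let $\cD' \subset \Sp_\TT$ be the localizing tensor ideal of those $N$
with $\cO_{[x-y]} \otimes y^*N \in \cD$.  We must show that it contains
the unit.  It contains $\TT_+$, because
\begin{equation*}
  \cO_{[x-y]} \otimes \cO_{[y]} \simeq \cO_{[x]} \otimes \cO_{[y]},
\end{equation*}
both sides being dual to the free orbit.

Next we claim that $\cD'$ contains $S^{\infty[2y]}$ and
$S^{\infty[3y]}$.  For $m = 1,2$, consider
\begin{equation*}
  V = m[x-y] + [x+my], \qquad q(V) = (m+1)x^2 + (m^2+m)y^2.
\end{equation*}
There is no mixed term, so $\cO(-V) \in \cD$, and hence $\cO_V \in
\cD$.  The sphere $S(V)$ is the join of $S(m[x-y])$ and $S([x+my])$.
The character $(m+1)y$ is trivial on every isotropy group of the
product of these two spheres, so the dual of that product is
annihilated by $S^{\infty[(m+1)y]}$.  It follows that
\begin{equation*}
  \cO_V \otimes S^{\infty[(m+1)y]} \simeq
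  \bigl(\cO_{m[x-y]} \oplus \cO_{[x+my]}\bigr) \otimes S^{\infty[(m+1)y]},
\end{equation*}
and both summands lie in $\cD$.  This proves the claim for $m=1$.

For $m=2$, it remains to see that $\cO_{[x-y]}$ lies in the thick
subcategory generated by $\cO_{2[x-y]}$.  In $\Sp_\TT$, the object
$S(L\oplus L)_+$ is the cofiber of a map $d\colon \Sigma\TT_+ \to
\TT_+$.  The group $[\Sigma^2\TT_+,\TT_+]^\TT = \pi_2\mathbb S \oplus
\pi_1\mathbb S$ consists of multiples of $\eta$, so $d^8 = 0$.  Thus
$\TT_+$ is a retract of the cofiber of $d^8$, which is an iterated
extension of suspensions of $S(L\oplus L)_+$.  Dualizing and pulling
back along $x-y$ finishes the proof of the claim.

Finally, the unit of $\Sp_\TT$ is an iterated extension of
\begin{equation*}
  S^{\infty[2y]}, \quad
  S(\infty[2y])_+ \wedge S^{\infty[3y]}, \quad
  S(\infty[2y])_+ \wedge S(\infty[3y])_+.
\end{equation*}
The first two lie in $\cD'$ by the claim.  The last one is free, hence
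built from $\TT_+$.  This proves theorem~\ref{thm:kunneth}.

\subsection{Extension of scalars}

For an $E_\infty$-algebra $B$ over $A$, the rings $R_T \otimes_A B$
form a global ring $R \otimes_A B$.  Fixed points commute with
$-\otimes_A B$, so it again satisfies (S) and (B).

\begin{corollary}
  \label{cor:scalars}
  For every map $R \to R'$ in $\cG$, with underlying map $A \to A'$,
  the induced map $R \otimes_A A' \to R'$ is an equivalence.
\end{corollary}

\begin{proof}
  By theorem~\ref{thm:kunneth}, it suffices to compare fixed points
  after twisting by $\sum k_i[x_i]$.  By \eqref{eq:external}, we are
  reduced to the maps $\Gamma_k \otimes_A A' \to \Gamma'_k$.  These
  are equivalences by (B) and \eqref{eq:gamma}.
\end{proof}

Thus $R \mapsto A$ is a left fibration $\cG \to \CAlg$, and
$\cG_{R/} \simeq \CAlg_A$.  We write $\cG(A)$ for its fiber over $A$,
which is a space.

\section{Elliptic curves from global rings}
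\label{sec:curves}

In this section, we fix $R \in \cG$ and assume that $A$ is an
$E_\infty$-algebra over $\MUP$.  We use the resulting unit in $\pi_2A$
to suppress even suspensions.  We do not assume that $A$ is even, or
that $A_0 = \pi_0A$ is noetherian.

\begin{theorem}
  \label{thm:curve}
  There is an oriented elliptic curve $\sE$ over $A$ and an
  equivalence $\cC_\bullet \simeq \QCoh(\sE_\bullet)$ of functors
  $\Tori^\op \to \CAlg(\PrL)_{\Mod_A/}$.
\end{theorem}

We first construct $\sE$ as a possibly singular cubic.  Then we prove
that it is smooth, and finally we give it a group structure.

\subsection{The underlying cubic}
\label{sec:cubic}

For $\TMF$, the cell structure in the next lemma appears in
\cite{LY,BM}.

\begin{lemma}
  For $k \geq 2$, the sequence \eqref{eq:gamma} splits.
\end{lemma}

\begin{proof}
  By the Adams isomorphism, $\Gamma_k$ is the cofiber of a map $A
  \otimes \Sigma\CP^{k-1}_+ \to \Gamma_0$.  Its composition with the
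  restriction $\Gamma_0 \to A$ is obtained by extension of scalars
  from the corresponding map for the sphere.  It is null, since
  $\MU^{-1}(\CP^{k-1}) = 0$.  So the restriction extends to $\Gamma_k$,
  and gives a retraction of $A \simeq \Gamma_1 \to \Gamma_k$.  The
  quotient is $\Gamma_k/\Gamma_1 \simeq A \otimes \Sigma^2\CP^{k-1}$,
  and its projection to the top cell splits because $A$ is complex
  oriented.
\end{proof}

Let $a \in \pi_0\Gamma_1$ be the Euler class.  Choose $X \in
\pi_0\Gamma_2$ and $Y \in \pi_0\Gamma_3$ that restrict to $1$ on the
trivial group, and give $a,X,Y$ the weights $1,2,3$.  By induction on
$k \geq 1$, the $\pi_*A$-module $\pi_*\Gamma_k$ is free on the
monomials $a^iX^jY^\epsilon$ of weight $k$ with $\epsilon \leq 1$.
Since $Y^2-X^3$ is divisible by $a$, the graded ring $A_0 \oplus
\bigoplus_{k\geq1}\pi_0\Gamma_k$ has the form
\begin{equation*}
  A_0[a,X,Y]/(Y^2 + c_1aXY + c_3a^3Y - X^3 - c_2a^2X^2 - c_4a^4X - c_6a^6).
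\end{equation*}
Its projective spectrum is a Weierstrass cubic $C$ over $A_0$.  It is
covered by the affine open sets $C_0 = \{a \neq 0\}$ and $C_1 = \{XY
\neq 0\}$.

The same elements define idempotent algebras
\begin{equation*}
  U_0 = \cO[a^{-1}], \quad U_1 = \cO[(XY)^{-1}], \quad
  U_{01} = U_0 \otimes U_1
\end{equation*}
in $\cC_\TT$, as the usual telescopes.  Since $XY$ is invertible on
the trivial group, we have $\cO/a \otimes \cO/XY = 0$.  Therefore
\begin{equation*}
  \cC_\TT \simeq \Mod_{U_0}(\cC_\TT)
  \times_{\Mod_{U_{01}}(\cC_\TT)} \Mod_{U_1}(\cC_\TT).
\end{equation*}
The object $\cO([z])$ is trivialized over $U_0$ by $a$, and over $U_1$
by $Y/X$.  So each of the three categories is generated by its compact
unit, and is the category of modules over the $E_\infty$-ring
$\Gamma(U_i)$.  Passing to colimits, we find $\pi_*\Gamma(U_i) =
\pi_*A \otimes_{A_0} \cO_C(C_i)$.  Moreover, $\Gamma(U_{01})$ is
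obtained from $\Gamma(U_0)$ by inverting $XY/a^5$, and from
$\Gamma(U_1)$ by inverting $aX/Y$.

We can thus glue the two affine schemes $\Spec\Gamma(U_i)$ to a flat
spectral $A$-scheme $\sE$ with underlying scheme $C$.  By
theorem~\ref{thm:kunneth},
\begin{equation}
  \label{eq:qcoh}
  \cC_{\TT^r} \simeq \QCoh(\sE^r).
\end{equation}
Restriction to the trivial group sends $U_1$ to $A$.  It is therefore
pullback along a section $e$ of $\sE$, which lifts the point at
infinity of $C$.  The projections $\TT^2 \to \TT$ and the diagonal
$\TT \to \TT^2$ correspond to the projections of $\sE^2$ and its
diagonal $\Delta$.  In particular, $\cO_{[x-y]} = \Delta_*\cO$.

\subsection{Smoothness}

The module $\cO(-[x-y])$ on $\sE^2$ is invertible, and is the fiber of
$\cO \to \Delta_*\cO$.  Since $A$ is not connective, this does not by
itself say that the diagonal of $C$ is a Cartier divisor.  We use the
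string orientation once more.

\begin{lemma}
  \label{lem:cartier}
  The module $\mathcal I = \cO(-[x-y])$ is a line bundle on $\sE^2$.
\end{lemma}

\begin{proof}
  We use the following fact twice.  Let $Z$ be $C$ or $C \times C$,
  and let $Z' \subset Z$ be an open set meeting every fiber over
  $\Spec A_0$.  Then a local section of $\pi_nA \otimes \cO_Z$ that
  vanishes on $Z'$ is zero.  Indeed, $Z$ is flat and finitely
  presented with geometrically integral fibers, so $Z'$ is universally
  schematically dense \cite[11.10.10]{EGA}, and we may base change to
  the square-zero extension $A_0 \oplus \pi_nA$.

  Note that $\Delta^*\mathcal I \simeq \cO$.  Consider first the
  cofiber sequence $\cO \to \mathcal I^{-1} \to \Delta_*\cO$.  Its
  connecting map takes values in sections of $\pi_{-1}\cO$ supported
  on the diagonal, so it vanishes.  Thus, near each point of the
  diagonal, there is a section $s$ of $\pi_0\mathcal I^{-1}$ that
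  restricts to a generator along the diagonal.

  We want a section of $\pi_0\mathcal I$ with the same property.  Let
  $\pi\colon \sE^2 \to \sE$ be the projection to the coordinate $y$,
  and put $P_j = \pi_*\cO(3[x]-j[x-y])$.  By \eqref{eq:restriction},
  there are cofiber sequences
  \begin{equation*}
    P_{j+1} \to P_j \to \cO(3[y]).
  \end{equation*}
  The module $P_0 = \cO \otimes_A \Gamma_3$ is free of rank $3$.  It
  surjects onto $\cO(3[y])$ on homotopy sheaves, since $a^3$ and $Y$
  have no common zero.  So $P_1$ is locally free of rank $2$.  Next,
  \begin{equation*}
    3x^2 - 2(x-y)^2 = (x+2y)^2 - 6y^2.
  \end{equation*}
  By (S), and by (B) in the coordinates $(y,x+2y)$, we get $P_2 \simeq
  \cO(-6[y])$.  So $P_2$ is a line bundle.

  The pullback of $P_1 \to \cO(3[y])$ along $e$ is the map $\Gamma_2
  \to \Sigma^4A$ of \eqref{eq:gamma}, which is split surjective.  By
  Nakayama's lemma, $\pi_0P_1 \to \pi_0\cO(3[y])$ is surjective on a
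  neighborhood of $e$.  The connecting map to $\pi_{-1}P_2$ vanishes
  on that neighborhood, and hence everywhere.  So $\pi_0P_1 \to
  \pi_0\cO(3[y])$ is surjective.  Trivializing $\cO(3[x])$ locally, we
  obtain the desired section $f$ of $\pi_0\mathcal I$.

  The product $fs$ is a unit along the diagonal, and hence near it.
  There $f$ trivializes $\mathcal I$.  Away from the diagonal, the
  Euler class does.
\end{proof}

The map $\cO \to \Delta_*\cO$ is surjective on homotopy sheaves, so
$\pi_0\mathcal I$ is the ideal of the diagonal in $C \times C$.  By the
lemma, this ideal is invertible.  The diagonal is flat over the second
factor, so every closed point of every geometric fiber of $C$ is a
Cartier divisor.  Hence $C$ is smooth.

\subsection{The group structure and the orientation}
\label{sec:group}

For $B \in \CAlg_A$, let $\cP_T(B)$ be the space of $A$-linear
symmetric monoidal left adjoints $F\colon \cC_T \to \Mod_B$.  This is a
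Zariski sheaf in $B$.  By theorem~\ref{thm:kunneth}, the functor $BT
\mapsto \cP_T$ preserves finite products.

The subsheaf of $\cP_\TT$ on which $B \to F(U_i)$ is an equivalence is
represented by $\Spec\Gamma(U_i)$, and the two such subsheaves meet in
$\Spec\Gamma(U_{01})$.  Their union therefore identifies $\sE$ with a
subsheaf of $\cP_\TT$.  Another choice of $X$ and $Y$ gives another
affine cover of $\sE$, so this subsheaf depends only on $\cC_\bullet$.

It contains the zero section $e$, and we claim that it is closed under
the difference map $\delta\colon \cP_\TT^2 \to \cP_\TT$.  By
lemma~\ref{lem:cartier}, $\delta^*a$ and $\delta^*(XY)$ are sections
of line bundles on $\sE^2$.  The first is invertible off the diagonal,
and the second along it.  Their nonvanishing loci thus cover $\sE^2$,
and $\delta$ maps these loci to $\Spec\Gamma(U_0)$ and
$\Spec\Gamma(U_1)$.  This proves the claim.

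Let $\sE_T \subset \cP_T$ consist of the points that every character
of $T$ sends into $\sE$.  This is a subfunctor of $\cP_\bullet$, and
$\sE_{\TT^r} = \sE^r$ by the claim.  So $\sE$ is a preoriented elliptic
curve.  The tautological functors $\cC_T \to \QCoh(\sE_T)$ are natural
in $BT$, and are the equivalences \eqref{eq:qcoh}.

The preorientation $B\TT \to \sE(A)$ gives, on loop spaces, a map
$e^*e_*\cO \to A^{\TT_+}$ to the $A$-valued cochains on the circle.
On augmentation ideals, this is the suspension of the Bott map.  Hence
the preorientation is an orientation if and only if this map is an
equivalence \cite[section~4.3]{EllII}.  It is one here, because
$e_*\cO$ is the dual of $\cO \otimes \TT_+$ and $e^*$ takes the
underlying spectrum.  This proves theorem~\ref{thm:curve}.

\section{The theorem of the cube for topological modular forms}
\label{sec:tmf}

In this section, we show that $\gTMF$ belongs to $\cG$.  Equivariant
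string orientations of $\TMF$ are discussed in \cite{Survey,LY}, and we
claim no novelty for the statement.  We include a proof of the case we
need.

\subsection{Review of equivariant $\TMF$}

Let $\cC_\bullet\colon \Tori^\op \to \CAlg(\PrL)$ be any functor, and
let $e\colon * \to BT$ be the base point.  We call a transformation
$\phi\colon \Sp_\bullet \to \cC_\bullet$ \emph{normalized} if, for
every $T$, the map $\phi(T_+^\vee) \to e_*\cO$ adjoint to evaluation at
the identity is an equivalence.  The transformation attached to a
global ring is normalized.

Gepner, Linskens and Pol \cite{GLP}, building on \cite{GM}, construct a
normalized transformation $\phi\colon \Sp_\bullet \to
\QCoh(\sU_\bullet)$.  The global ring $\gTMF$ is obtained by applying
the right adjoints of $\phi$ to the structure sheaves.  Thus
\begin{equation*}
  \gTMF_n(T,V) = \pi_n\Gamma(\sU_T,\phi(S^V)), \qquad
  \phi(S^{[x]}) = x^*\cO(e).
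\end{equation*}
By Riemann--Roch, the derived pushforward of $\cO(e)$ along an elliptic
curve is the structure sheaf of the base.  So $\gTMF$ satisfies (B).

We also need the following known facts.
\begin{enumerate}
\item Global sections give an equivalence $\QCoh(\sM) \simeq
  \Mod_\TMF$ \cite{MM}, and every invertible $\TMF$-module is a
  suspension of $\TMF$ \cite{MS}.
\item An integer multiple $m\Delta^k$ of a power of the discriminant
  lifts to $\pi_{24k}\TMF$ if and only if $24$ divides $mk$
  \cite[proposition~4.6]{Hopkins}, \cite{BR}.
\item The group $\pi_{24k-2}\TMF$ is killed by $2$, and vanishes if
  $4$ divides $k$.  Moreover, $\pi_0\TMF = \ZZ[j]$, the groups
  $\pi_{-1}\TMF$, $\pi_{-2}\TMF$, $\pi_{-3}\TMF$ vanish, and
  $\pi_{-4}\TMF$ is torsion-free \cite{Bauer}, \cite[chapters~9
  and~13]{BR}.
\end{enumerate}

\subsection{Line bundles on powers of the universal curve}

\begin{lemma}
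  \label{lem:seesaw}
  Let $\cN$ be a line bundle on $\sU^r$ such that $\pi_0\cN$ is
  trivial and the restriction of $\cN$ to the origin $\sM$ is trivial.
  Suppose that $r \leq 2$, or that $r = 3$ and $\cN$ is equivalent to
  its pullback under the exchange of the first two factors.  Then
  $\cN$ is trivial.
\end{lemma}

\begin{proof}
  We argue by induction on $r$, the case $r=0$ being clear.  Let
  $p\colon \sU^r \to \sU^{r-1}$ forget the last coordinate $z$, and let
  $i$ be its zero section.  By induction, $i^*\cN$ is trivial.

  By Riemann--Roch, $\cK = p_*(\cN([z]))$ is a line bundle with
  $\pi_0\cK = p_*\pi_0\cN$ trivial.  The counit $s\colon p^*\cK \to
  \cN([z])$ maps $\pi_0p^*\cK$ isomorphically onto the subsheaf
  $\pi_0\cN$.  The obstruction to lifting $s$ to $\cN$ is
  \begin{equation*}
    o = i^*s\colon \cK \to \Sigma^2i^*\cN.
  \end{equation*}
  If $o = 0$, then $\cN \simeq p^*\cK$, and so $\cN \simeq p^*i^*\cN$
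  is trivial.

  Let $r = 1$.  By fact (1), and since the Hodge bundle has order $12$,
  we have $\cK \simeq \Sigma^{24k}\cO$ for some $k$.  Thus $o \in
  \pi_{24k-2}\TMF$.  By fact (3), $2s$ lifts to $\cN$, and on $\pi_0$
  the lift is twice an isomorphism.  Its restriction to the origin is
  an element of $\pi_{24k}\TMF$ whose modular form is $\pm2\Delta^k$.
  By fact (2), $12$ divides $k$.  Hence $o = 0$ by fact (3).

  Let $r \geq 2$.  The restriction of $\cN$ to the fiber of $p$ over
  the origin is trivial, by the case $r=1$.  So $\cK$ is trivial at the
  origin, and therefore trivial by induction.  Thus we may regard $o$
  as an element of $\pi_{-2}\Gamma(\sU^{r-1},\cO)$, a group computed
  by \eqref{eq:splitting}.  For $r=2$, it is $\pi_{-2}\TMF \oplus
  \pi_{-3}\TMF = 0$.

  For $r=3$, we find
  \begin{equation*}
    \pi_0\Gamma(\sU^2,\cO) = \ZZ[j], \qquad
    \pi_{-2}\Gamma(\sU^2,\cO) = \pi_{-4}\TMF \cdot \tilde t_x\tilde t_y.
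  \end{equation*}
  By the first formula, $\cK^{-1} \otimes i^*\cN$ has exactly two
  trivializations up to homotopy, as does its sheaf $\pi_0$.  We choose
  the one inducing the canonical isomorphism $p_*\pi_0\cN \cong
  i^*\pi_0\cN$.  Then $o$ depends only on the equivalence class of
  $\cN$, and is natural under the exchange of $x$ and $y$.  So $o$ is
  invariant under that exchange.  By the second formula, the exchange
  acts by $-1$ on a torsion-free group, whence $o = 0$.
\end{proof}

\begin{proposition}
  \label{prop:tmf}
  The global ring $\gTMF$ is string orientable and gaugeable.
\end{proposition}

\begin{proof}
  The line bundle $\phi(S^\Theta)$ on $\sU^3$ is symmetric, and is
  trivial at the origin because $\dim\Theta = 0$.  Its sheaf $\pi_0$
  is trivial by the classical theorem of the cube for $\cO(e)$.  By
  lemma~\ref{lem:seesaw}, it is trivial.  A trivialization and its
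  inverse give elements of $\gTMF_0(\TT^3,\pm\Theta)$ with product
  $1$.  Now apply lemma~\ref{lem:cube} and proposition~\ref{prop:B}.
\end{proof}

\section{The universal property}
\label{sec:universal}

In this section, we finish the proof of theorem~\ref{thm:main}.  By
proposition~\ref{prop:tmf}, extension of scalars defines, for each
$E_\infty$-ring $A$, a map
\begin{equation}
  \label{eq:classify}
  \Map_\CAlg(\TMF,A) \to \cG(A).
\end{equation}
By corollary~\ref{cor:scalars}, its fiber over $R$ is $\Map(\gTMF,R)$.

\subsection{The periodic case}

\begin{proposition}
  \label{prop:periodic}
  If $A$ is an $E_\infty$-algebra over $\MUP$, then
  \eqref{eq:classify} is an equivalence.
\end{proposition}

\begin{proof}
  First, taking global sections gives an equivalence $\sM(A) \simeq
  \Map(\TMF,A)$; cf.\ \cite{MM,BDL}.  Indeed, the classical stack
  underlying $\sM \times \Spec\MUP$ classifies elliptic curves with a
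  formal coordinate, and is an affine scheme.  So the product is
  affine, and its ring of functions is $\TMF \otimes \MUP$ by fact (1).

  Let $\mathcal Z$ be the space of functors $\Tori^\op \to
  \CAlg(\PrL)_{\Mod_A/}$, and consider
  \begin{equation*}
    \sM(A) \to \cG(A) \to \mathcal Z,
  \end{equation*}
  where the second map sends $R$ to $\cC_\bullet$.  We claim that the
  composition sends $\sE$ to $\QCoh(\sE_\bullet)$.  For $R = \gTMF
  \otimes_\TMF A$, the transformation $\phi$ induces functors $\cC_T
  \to \QCoh(\sE_T)$, natural in $BT$ and $\sE$.  Both sides satisfy the
  K\"unneth formula, so we may take $T = \TT$.  There the functor sends
  the generators $\cO(k[z])$ to the generators $\cO(ke)$.  It is an
  equivalence on their sections by (B) and \eqref{eq:gamma}, which
  proves the claim.

  The construction of section~\ref{sec:group} is natural in
  equivalences of $\cC_\bullet$.  Applied to $\QCoh(\sE_\bullet)$, it
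  returns $\sE_\bullet$, with the identity as tautological functor.
  Hence the composition above is an inclusion of path components.  So
  is $\cG(A) \to \mathcal Z$, by corollary~\ref{cor:modules}.  The two
  have the same image by theorem~\ref{thm:curve}.
\end{proof}

\subsection{Descent}

We have not assumed that $A$ is complete with respect to complex
bordism in any sense.  It turns out that the axioms imply this.

\begin{proposition}
  \label{prop:descent}
  For every $R \in \cG$, the ring $A$ lies in the thick tensor ideal
  of $\Mod_A$ generated by $A \otimes \MUP$.
\end{proposition}

\begin{proof}
  Let $n$ be $3$ or $5$, let $C_n \subset \TT$ be the subgroup of order
  $n$, and let $B_n = (\Phi^{C_n}R_\TT)[1/n]$ be the localized
  geometric fixed points.  The group $C_n$ acts trivially on $A$, so
  isotropy separation gives
  \begin{equation}
    \label{eq:isotropy}
    \Gamma(\cO_{[nz]})[1/n] = R_\TT^{C_n}[1/n] \simeq A[1/n] \times B_n.
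  \end{equation}
  By (S) and \eqref{eq:euler}, $\Gamma(\cO_{[nz]})$ is the cofiber of a
  map from a suspension of $\Gamma_{-n^2}$ to $\Gamma_0$.  So $B_n$ is
  a dualizable $A[1/n]$-module.

  We claim that $B_n$ is complex orientable.  On $\TT^2$, with
  coordinates $z,y$, (S) provides an invertible element of
  $R_0(\TT^2,V)$ for
  \begin{equation*}
    V = ([z]-[0])^2([0]-[y]).
  \end{equation*}
  Both $z$ and $2z$ are nontrivial on $C_n$, so the part of $V$ fixed
  by $C_n \times 1$ is $[0]-[y]$.  Restrict to $C_n \times \TT$ and
  take geometric $C_n$-fixed points.  The map $z^*R_\TT \to R_{\TT^2}$
  is an equivalence on $C_n \times 1$, so the remaining circle acts
  trivially on the underlying ring $\Phi^{C_n}R_\TT$.  Passing to
  homotopy fixed points for that circle, we obtain a Thom class in
  $B_n$-cohomology for the universal line bundle.  This proves the
  claim.  It follows that the $A$-module $B_n$ is a retract of $B_n
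  \otimes \MU$, and so lies in our ideal.

  Let $A'$ be the finite localization of $A[1/n]$ that kills $B_n$.  It
  is an $E_\infty$-algebra over $A$, and it vanishes if and only if
  $A[1/n]$ lies in the thick subcategory generated by $B_n$.  Put $A''
  = A' \otimes \MUP$ and consider $R \otimes_A A''$.  By
  \eqref{eq:isotropy}, its $C_n$-fixed points are $A''$.  By
  theorem~\ref{thm:curve}, they are the functions on the $n$-torsion of
  an elliptic curve, and so are locally free of rank $n^2$.  Therefore
  $A'' = 0$.  The nilpotence theorem \cite{DHS}, applied to the unit,
  gives $A' = 0$.

  Thus our ideal contains $A[1/3]$, $A[1/5]$ and $A[1/15]$.  Hence it
  contains their pullback $A$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
  Let $R \in \cG$.  By proposition~\ref{prop:descent}, every $A$-module
  $M$ is the totalization of $M \otimes \MUP^{\otimes\bullet+1}$.
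  Indeed, the modules for which the totalization tower is pro-constant
  with value $M$ form a thick tensor ideal containing $A \otimes \MUP$
  \cite[section~3]{Mathew}.  Applying this to all fixed point spectra
  of all $R_T$, we get
  \begin{equation*}
    \Map(\gTMF,R) \simeq
    \operatorname{Tot}\Map(\gTMF, R \otimes \MUP^{\otimes\bullet+1}).
  \end{equation*}
  Each space on the right is contractible by
  proposition~\ref{prop:periodic}.  So $\gTMF$ is initial in $\cG$.
  The remaining statements follow from corollary~\ref{cor:scalars}.
\end{proof}

\subsection{Consequences for field theories}

A compact abelian Lie group $G$ embeds in a torus $T$.  For a
$G$-manifold $X$, we write $R_G(X)$ for the $R_T$-cohomology spectrum
of $T \times_G X$.

\begin{corollary}
  \label{cor:eft}
  Let $R$ be a string orientable and gaugeable global ring.
  \begin{enumerate}
  \item There are natural multiplicative maps $\TMF_G(X) \to R_G(X)$,
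    and they commute with every map of global rings $R \to R'$ in
    $\cG$.
  \item For compact $X$, they induce equivalences $\TMF_G(X)
    \otimes_\TMF A \simeq R_G(X)$.  In particular, they are
    equivalences for all $G$ and all compact $X$ as soon as
    $\pi_*\TMF \to \pi_*A$ is bijective.
  \item The ring $\pi_*A$ has a unit in degree $576$.
  \item Every map of global rings $R \to \gTMF$ has a section.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Items (1) and (4) follow from initiality.  Item (2) follows from the
  second statement of theorem~\ref{thm:main}, since $T \times_G X$ is a
  finite $T$-complex.  The unit in (3) is the image of a lift of
  $\Delta^{24}$.
\end{proof}

\begin{remark}
  Take $R' = \gTMF \otimes \mathbb C$ in item (1).  If field theories
  form an object of $\cG$ and the partition function is a map of global
  rings to $R'$, then the theory attached to a $\TMF$ class
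  automatically has the complexification of that class as its partition
  function.  This is the $2\vert1$-dimensional counterpart of the
  compatibility with the Chern character proved in \cite{Stoffel}.
\end{remark}

\begin{remark}
  Gauging cannot be omitted from theorem~\ref{thm:main}.  Equivariant
  complex $K$-theory is string orientable, but its class $t$ vanishes,
  so (G3) fails.  On the other hand, every $\TMF$-algebra, such as Tate
  $K$-theory, satisfies both axioms.  So the axioms alone cannot show
  that \eqref{eq:comparison} is bijective.  For a model that satisfies
  them, the Stolz--Teichner conjecture amounts to the statement that
  field theories are the initial example, and this statement makes no
  reference to elliptic curves.
\end{remark}

\appendix

\section{Recovering a global ring from its modules}
\label{sec:modules}

We show here that the functor $\cC_\bullet$ determines the
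transformation $\Sp_\bullet \to \cC_\bullet$.  This is a uniqueness
statement for the construction of \cite{GM,GLP}.

\begin{proposition}
  \label{prop:normalized}
  For any functor $\cC_\bullet\colon \Tori^\op \to \CAlg(\PrL)$, the
  space of normalized transformations $\phi\colon \Sp_\bullet \to
  \cC_\bullet$ is empty or contractible.
\end{proposition}

\begin{proof}
  In $\CAlg(\PrL)$, the category $\Sp_T$ is obtained from $T$-spaces by
  freely making the terminal object a zero object and inverting the
  representation spheres \cite[appendix~C]{GM}.  So restricting $\phi$
  to compact $T$-spaces is an inclusion of path components.  Compact
  $T$-spaces become dualizable, so we may equally well consider the
  functors $X \mapsto \phi(X_+^\vee)$.  Their source is cocartesian
  monoidal, so they are the same as functors to $\CAlg(\cC_T)$
  preserving finite coproducts \cite[section~3.2.4]{HA}.

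  Let $\cJ$ be the category of pairs $(T,X)$, with $X$ a compact
  $T$-space.  A morphism $(T_1,X_1) \to (T,X)$ consists of $\alpha\colon
  BT_1 \to BT$ and a map $X_1 \to \alpha^*X$.  Let $\mathcal A \to
  \Tori^\op$ be the cocartesian fibration with fibers $\CAlg(\cC_T)$.
  By the previous paragraph, the space of transformations $\phi$ is a
  union of components in the space of functors $F\colon \cJ^\op \to
  \mathcal A$ over $\Tori^\op$.

  Let $\cJ_0 \subset \cJ$ consist of the pairs in which $X$ is an
  orbit.  A morphism $(T_1,T_1/H_1) \to (T,X)$ factors universally
  through $(T,T/\alpha(H_1))$.  So the $T$-orbits over $X$ are cofinal
  in $(\cJ_0)_{/(T,X)}$.  Since $\phi(X_+^\vee)$ is the limit of the
  $\phi(O_+^\vee)$ over those orbits $O$, the functor $F$ is a relative
  right Kan extension from $\cJ_0^\op$.  By \cite[4.3.2.15]{HTT}, the
  map $\phi \mapsto F\vert_{\cJ_0^\op}$ is still an inclusion of path
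  components.

  It remains to see that this map is homotopic to a constant on
  normalized transformations.  The category $\cJ_0$ is equivalent to
  the category of diagrams
  \begin{equation*}
    BT \xrightarrow{\beta} BT' \xleftarrow{e} *
  \end{equation*}
  in $\Tori$ with $\beta$ induced by a surjection, the diagram
  corresponding to the orbit $O = \beta^*T'$.  Indeed, in both
  categories the space of morphisms over a given $\alpha$ is a
  $T'$-torsor if $\alpha$ carries one kernel into the other, and is
  empty otherwise.  Such a diagram gives natural morphisms
  \begin{equation*}
    (T,O) \to (T',T') \leftarrow (1,*)
  \end{equation*}
  in $\cJ_0$.  The functor $F$ sends $(1,*)$ to the initial object of
  its fiber.  It sends the first morphism to a cocartesian one because
  $\phi$ is natural, and the second to a cartesian one because $\phi$
  is normalized.  We obtain an equivalence $F(T,O) \simeq
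  \beta^*e_*\cO$, natural in $(T,O)$ and in $\phi$.  The right-hand
  side does not depend on $\phi$.
\end{proof}

\begin{corollary}
  \label{cor:modules}
  The map $R \mapsto \cC_\bullet$, from the space of global rings to
  the space of functors $\Tori^\op \to \CAlg(\PrL)$, is an inclusion of
  path components.
\end{corollary}

\begin{proof}
  Passing to modules is a fully faithful functor $\CAlg(\Sp_T) \to
  \CAlg(\PrL)_{\Sp_T/}$, compatible with change of group
  \cite[section~4.8.5]{HA}.  So global rings form a full subcategory of
  $\Fun(\Tori^\op,\CAlg(\PrL))_{\Sp_\bullet/}$.  Each fiber of our map
  is therefore a union of components of the space in
  proposition~\ref{prop:normalized}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS} M.~Ando, M.~J. Hopkins and N.~P. Strickland,
  \emph{Elliptic spectra, the Witten genus and the theorem of the
    cube}, Invent. Math. \textbf{146} (2001).

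\bibitem{BDL} W.~Balderrama, J.~M. Davies and S.~Linskens,
  \emph{Affineness and reconstruction in complex-periodic geometry},
  preprint, 2025.

\bibitem{Bauer} T.~Bauer, \emph{Computation of the homotopy of the
    spectrum tmf}, Geom. Topol. Monogr. \textbf{13} (2008).

\bibitem{BM} T.~Bauer and L.~Meier, \emph{Topological Jacobi forms},
  preprint, 2025.

\bibitem{BE20} D.~Berwick-Evans, \emph{Chern characters for
    supersymmetric field theories}, arXiv:2010.03663.

\bibitem{BE23} D.~Berwick-Evans, \emph{How do field theories detect the
    torsion in topological modular forms?}, preprint, 2023.

\bibitem{BE24} D.~Berwick-Evans, \emph{Elliptic cohomology and quantum
    field theory}, arXiv:2408.07693.

\bibitem{BR} R.~R. Bruner and J.~Rognes, \emph{The Adams spectral
    sequence for topological modular forms}, Math. Surveys Monogr.
  \textbf{253}, Amer. Math. Soc., 2021.

\bibitem{Cheung} P.~Cheung, \emph{Supersymmetric field theories and
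    cohomology}, arXiv:0811.2267.

\bibitem{DHS} E.~S. Devinatz, M.~J. Hopkins and J.~H. Smith,
  \emph{Nilpotence and stable homotopy theory I}, Ann. of Math.
  \textbf{128} (1988).

\bibitem{GLP} D.~Gepner, S.~Linskens and L.~Pol, \emph{Global 2-rings
    and genuine refinements}, arXiv:2407.05124.

\bibitem{GM} D.~Gepner and L.~Meier, \emph{On equivariant topological
    modular forms}, Compos. Math. \textbf{159} (2023).

\bibitem{Greenlees} J.~P.~C. Greenlees, \emph{Rational
    $S^1$-equivariant elliptic cohomology}, Topology \textbf{44} (2005).

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
    alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES
  \textbf{28} (1966).

\bibitem{Hausmann} M.~Hausmann, \emph{Global group laws and equivariant
    bordism rings}, Ann. of Math. \textbf{195} (2022).

\bibitem{Hopkins} M.~J. Hopkins, \emph{Algebraic topology and modular
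    forms}, Proceedings of the ICM (Beijing, 2002), vol.~I.

\bibitem{JFY} T.~Johnson-Freyd and M.~Yamashita, \emph{On the 576-fold
    periodicity of the spectrum SQFT: the proof of the lower bound via
    the Anderson duality pairing}, preprint, 2024.

\bibitem{LY} Y.-H. Lin and M.~Yamashita, \emph{Topological elliptic
    genera I: the mathematical foundation}, arXiv:2412.02298.

\bibitem{LNP} S.~Linskens, D.~Nardin and L.~Pol, \emph{Global homotopy
    theory via partially lax limits}, Geom. Topol. \textbf{29} (2025).

\bibitem{Survey} J.~Lurie, \emph{A survey of elliptic cohomology},
  Algebraic topology, Abel Symp. \textbf{4}, Springer, 2009.

\bibitem{HTT} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud.
  \textbf{170}, Princeton Univ. Press, 2009.

\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{EllII} J.~Lurie, \emph{Elliptic cohomology II: orientations},
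  2018.

\bibitem{Mathew} A.~Mathew, \emph{The Galois group of a stable homotopy
    theory}, Adv. Math. \textbf{291} (2016).

\bibitem{MM} A.~Mathew and L.~Meier, \emph{Affineness and chromatic
    homotopy theory}, J. Topol. \textbf{8} (2015).

\bibitem{MS} A.~Mathew and V.~Stojanoska, \emph{The Picard group of
    topological modular forms via descent theory}, Geom. Topol.
  \textbf{20} (2016).

\bibitem{Pei} D.~Pei, \emph{Construction of holomorphic SCFTs with
    minimal index}, arXiv:2610.33165.

\bibitem{Schwede} S.~Schwede, \emph{Global homotopy theory}, New Math.
  Monogr. \textbf{34}, Cambridge Univ. Press, 2018.

\bibitem{Segal} G.~Segal, \emph{Elliptic cohomology}, S\'eminaire
  Bourbaki, exp.~695, Ast\'erisque \textbf{161--162} (1988).

\bibitem{Stoffel} A.~Stoffel, \emph{Supersymmetric field theories from
    twisted vector bundles}, arXiv:1801.03016.

\bibitem{ST04} S.~Stolz and P.~Teichner, \emph{What is an elliptic
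    object?}, Topology, geometry and quantum field theory, London Math.
  Soc. Lecture Note Ser. \textbf{308}, 2004.

\bibitem{ST11} S.~Stolz and P.~Teichner, \emph{Supersymmetric field
    theories and generalized cohomology}, Proc. Sympos. Pure Math.
  \textbf{83}, Amer. Math. Soc., 2011.

\end{thebibliography}

\end{document}
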